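\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{MT}{Main Theorem}
\numberwithin{equation}{section}

\def\CC{{\mathbf C}}
\def\FF{{\mathbf F}}
\def\GG{{\mathbf G}}
\def\NN{{\mathbf N}}
\def\PP{{\mathbf P}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\TT{{\mathbf T}}
\def\ZZ{{\mathbf Z}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\gf{{\mathfrak f}}
\def\gg{{\mathfrak g}}
\def\gn{{\mathfrak n}}
\def\barql{\bar\QQ_{\ell}}
\def\ch{\operatorname{ch}}
\def\Tor{\operatorname{Tor}}

\begin{document}

\title{Selberg sums associated to simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finite field analogue of the Mukhin--Varchenko conjecture
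\cite{MV} for every simple Lie algebra and for characters of large order:
the character sum attached to a component of multiplicity one in a tensor
product is a product of Gauss sums. In arbitrary multiplicity we compute the
determinant of Frobenius.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
We fix a finite field $\FF$ with $q$ elements, of any characteristic, a non
trivial additive character $\psi$ and a multiplicative character $\chi$ of
$\FF$. For $x\in\ZZ$ we put $g(x)=-\sum_{t\in\FF^\times}\chi^x(t)\psi(t)$.

Let us begin by stating the conjecture of Mukhin and Varchenko in terms of
polynomials. Let $\gg$ be a complex simple Lie algebra, with simple roots
$\alpha_i$, $i\in I$, Weyl group $W$, length function $l$, and half sum of
positive roots $\rho$. We set $w\cdot\lambda=w(\lambda+\rho)-\rho$,
$d_\alpha=(\alpha,\alpha)/2$ and $d_i=d_{\alpha_i}$, with $d_\alpha=1$ for short
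roots. Let $\lambda,\mu,\nu$ be dominant integral weights such that
$$
\beta:=\lambda+\mu-\nu=\sum k_i\alpha_i,\qquad k_i\in\NN,
$$
and put $|\beta|=\sum k_i$. Let $X_\beta$ be the affine space of tuples
$f=(f_i)$ of monic polynomials with $\deg f_i=k_i$. The master function is
\begin{equation}\label{master}
\Phi(f)=\prod_i f_i(0)^{(\lambda,\alpha_i)}f_i(1)^{(\mu,\alpha_i)}
{\rm Disc}(f_i)^{-d_i}\prod_{i<j}{\rm Res}(f_i,f_j)^{-(\alpha_i,\alpha_j)}.
\end{equation}
The conjecture \cite{MV} says that, if the irreducible module $V(\nu)$ occurs
exactly once in $V(\lambda)\otimes V(\mu)$, then the integral of $|\Phi|^{s}$
over a suitable chain in the space of roots is a product of Gamma functions.
For ${\mathfrak{sl}}_2$ this is Selberg's integral. Families of higher rank
were evaluated in \cite{TV}, \cite{MT} and \cite{W}; see the survey \cite{FW}.

Over $\FF$, in rank greater than one, tuples with multiple or common roots have
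to be taken into account. Assume $\chi(-1)=1$. For $x\in\bar\FF$, put
$\lambda_x=\lambda$ if $x=0$, $\lambda_x=\mu$ if $x=1$, and $\lambda_x=0$
otherwise. For $f\in X_\beta(\FF)$ let
$\kappa_x=\lambda_x-\sum_i{\rm ord}_x(f_i)\alpha_i$. We set $H(f)=0$ unless
every $\kappa_x$ has the form $w_x\cdot\lambda_x$ with $w_x\in W$, and in that
case
\begin{equation}\label{H}
H(f)=\chi\Bigl(\prod_{\{x,y\}}(x-y)^{-(\kappa_x,\kappa_y)}\Bigr)
\prod_v(-1)^{l(w_v)}\tau(\lambda_v,w_v)^{\deg v}.
\end{equation}
The first product is over the two-element subsets of $\bar\FF$ and is well
defined in $\FF^\times/\pm1$. The second is over the closed points of the
affine line, and
\begin{equation}\label{tau}
\tau(\lambda,w)=q^{|\lambda-w\cdot\lambda|-l(w)}
\prod_{\alpha>0,\ w\alpha<0}g\bigl(-(\lambda+\rho,\alpha)\bigr).
\end{equation}
These local factors are the stable coefficients of Brubaker, Bump and Friedberg
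\cite{BBF}. If $\prod f_i$ is squarefree and does not vanish at $0$ or $1$,
then $H(f)$ is the product of $\chi(\Phi(f))$, of the M\"obius function of
$\prod f_i$, and of the constant $\prod g(-d_i)^{k_i}$. The counterpart of the
integral is
$$
S(\lambda,\mu,\nu)=\sum_{f\in X_\beta(\FF)}H(f).
$$

Let $P$ be Kostant's partition function. For arbitrary weights put
\begin{equation}\label{M}
M(\lambda',\mu',\nu')=\sum_{w,w'\in W}(-1)^{l(w)+l(w')}
P(w\cdot\lambda'+w'\cdot\mu'-\nu').
\end{equation}
By Steinberg's formula, this is the multiplicity of $V(\nu')$ in
$V(\lambda')\otimes V(\mu')$ when the three weights are dominant. Finally, let
\begin{equation}\label{Pi}
\begin{split}
\Pi(\lambda,\mu,\nu)=\prod_{\alpha>0}\Biggl[\
&\prod_{0<2n<\langle\lambda+\rho,\alpha^\vee\rangle}
\Bigl(\frac{g((\lambda+\rho,\alpha)-nd_\alpha)}{g(nd_\alpha)}
\Bigr)^{M(\lambda-n\alpha,\mu,\nu)}\\
\cdot&\prod_{0<2n<\langle\mu+\rho,\alpha^\vee\rangle}
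\Bigl(\frac{g((\mu+\rho,\alpha)-nd_\alpha)}{g(nd_\alpha)}
\Bigr)^{M(\lambda,\mu-n\alpha,\nu)}\\
\cdot&\prod_{n>0}
\Bigl(\frac{g(nd_\alpha)}{g((\nu+\rho,\alpha)+nd_\alpha)}
\Bigr)^{M(\lambda,\mu,\nu+n\alpha)}\Biggr].
\end{split}
\end{equation}

\begin{MT}
Assume that $\chi(-1)=1$ and that the order of $\chi$ exceeds
$3|\beta|^2+(\lambda+\mu+2\rho,\beta)$. Let $M$ be the multiplicity of $V(\nu)$
in $V(\lambda)\otimes V(\mu)$. Then $S(\lambda,\mu,\nu)$ is the trace of
Frobenius on an intersection cohomology group of $X_\beta$ which has dimension
$M$ and is pure of weight $2|\beta|$. The determinant of Frobenius on this
group is $q^{M|\beta|}\,\Pi(\lambda,\mu,\nu)$. In particular, if $M=1$, then
$$
S(\lambda,\mu,\nu)=q^{|\beta|}\,\Pi(\lambda,\mu,\nu).
$$
\end{MT}

For example, if $V(\lambda^*)$ is the dual of $V(\lambda)$, one obtains the
inverse of Weyl's dimension formula with integers replaced by Gauss sums:
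\begin{equation}\label{weyl}
S(\lambda,\lambda^*,0)=q^{|\lambda+\lambda^*|}
\prod_{\alpha>0}\frac{g((\rho,\alpha))}{g((\lambda+\rho,\alpha))}.
\end{equation}
We actually prove a more general statement, Theorem \ref{general}. It allows
generalized Verma modules, and replaces the bound on the order by a finite list
of nonresonance conditions. Resonant characters are not treated. When
$\chi(-1)=-1$ we obtain the determinant only up to sign, see (4.5).

For $\gg={\mathfrak{sl}}_2$ the evaluation was conjectured by Evans \cite{E1}
and proved by Anderson \cite{A} and Evans \cite{E2}. A geometric treatment is
given in \cite{DL1}, and an interpretation through Coulomb branches in
\cite{LS}. We know of no earlier evaluation in higher rank, nor of a precise
conjecture in print. The formulas of type $A$ in \cite{RV} are of a different
nature, since they take values in $\FF_p$. The link between coefficients of
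multiple Dirichlet series and intersection complexes is due to Sawin \cite{Sa},
and functional equations for these series are proved in \cite{SW}. Determinants
of Frobenius for complements of hyperplane arrangements were computed in
\cite{Lo}. Here we need an isotypic part of the intersection cohomology.

We use the technique applied by Denef and Loeser to Coxeter arrangements
\cite{DL2}: a trace on a line is a determinant, this determinant is obtained
from Laumon's product formula at almost all primes of a number field, and
Chebotarev's theorem gives it at the remaining ones. No archimedean evaluation
is needed. The product formula determines only the dependence on $\lambda$ and
$\mu$. The constant factor, and the Frobenius eigenvalues \eqref{tau} on the
stalks, are forced by the vanishing of the cohomology outside the weight
polytopes.

The paper is organized as follows. Section 1 introduces the intersection
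complexes and describes their stalks. In section 2 we compute, over $\CC$, the
local monodromy needed in the product formula, which is applied in section 3.
In section 4 we determine the constants, prove the Main Theorem and give two
examples.

\section{Intersection complexes on spaces of coloured divisors}
\setcounter{subsection}{-1}
\subsection{The data}
From now on $\gg$ is semisimple, with root system $R$ and root lattice $Q$. Let
$(\,,\,)$ be any positive definite $W$-invariant form for which all the
$d_\alpha$ are integers. A \emph{weight} is an element of
$\Lambda=\{\lambda\in Q\otimes\QQ\mid(\lambda,Q)\subset\ZZ\}$. Put
$Q^+=\sum\NN\alpha_i$, and write $\gamma\le\gamma'$ if $\gamma'-\gamma\in Q^+$.
We set
$$
c_\lambda(\gamma)=(\lambda+\rho,\gamma)-\tfrac12(\gamma,\gamma)
=\tfrac12\bigl(\|\lambda+\rho\|^2-\|\lambda+\rho-\gamma\|^2\bigr).
$$
For $J\subset I$ we denote by $R_J$, $Q_J$, $W_J$ the objects attached to the
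subdiagram $J$. A \emph{marked weight} is a pair $(\lambda,J)$ with
$\langle\lambda,\alpha_j^\vee\rangle\in\NN$ for $j\in J$.

Fix $\beta\in Q^+$. The letter $\gamma$ will denote an element with
$0\le\gamma\le\beta$. We call $(\lambda,J)$ \emph{nonresonant} if, for
$0<\gamma\le\beta$,
$$
\chi^{c_\lambda(\gamma)}=1\quad\Longrightarrow\quad
c_\lambda(\gamma)=0\ \hbox{ and }\ \gamma\in Q_J.
$$
We make the following standing assumptions, in which the $\omega_i$ are the
fundamental weights.
\begin{enumerate}
\item[(a)] $\chi(-1)=1$, and $\chi^{nd_i}\ne1$ for $i\in I$ and
$1\le n\le|\beta|$.
\item[(b)] The marked weights $(0,I)$ and $(\omega_i,I)$ are nonresonant.
\end{enumerate}
They are inherited by subdiagrams.

Choose a prime $\ell\nmid q$ and an isomorphism $\barql\simeq\CC$. Let
$\cL_\chi$ be the Kummer sheaf of $\chi$. Cohomology is taken over $\bar\FF$,
and $F$ is the geometric Frobenius. For a complex $\cK$ on a variety $Z$ over a
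finite field we put
$$
\det(Z,\cK)=\prod_i\det\bigl(F,H^i_c(Z,\cK)\bigr)^{(-1)^i}.
$$

We view a point of $X_\gamma$, $\gamma=\sum k_i\alpha_i$, as a $Q^+$-valued
divisor on the affine line. Consider the open sets
$X^\circ_\gamma\subset U_\gamma\subset U'_\gamma\subset X_\gamma$, where
$U'_\gamma$ consists of the divisors avoiding $1$, $U_\gamma$ of those avoiding
$0$ and $1$, and $X^\circ_\gamma$ of those for which moreover $\prod f_i$ is
squarefree. Let $\cS$ be the rank one sheaf on $X_\gamma^\circ$ given by the
sign of the permutation of the roots. For weights $\lambda,\mu$, define $\Phi$
by \eqref{master}, and let $L$ be the twist of
$\Phi^*\cL_\chi\otimes\cS[|\gamma|]$ by the constant $\prod g(-d_i)^{k_i}$. We
denote by $K_\gamma(\lambda,\mu)$ the intermediate extension of $L$ to
$X_\gamma$. It is perverse and pure of weight $2|\gamma|$ \cite{BBD}. We denote
by $T_\gamma(\lambda)$ the stalk of $K_\gamma(\lambda,0)$ at the origin, that
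is, at the divisor supported at $0$.

\subsection{Homogeneity and factorization}
\begin{lem}\label{homog}
The complex $T_\gamma(\lambda)$ is pure of weight $2|\gamma|$. If
$\chi^{c_\lambda(\gamma)}\neq1$ it is zero, and so is the stalk at the origin
of $Rj_*j^*K_\gamma(\lambda,0)$, where $j$ is the inclusion of the set of
divisors avoiding $0$.
\end{lem}

\begin{proof}
For $\mu=0$, the function $\Phi$ is homogeneous of degree $c=c_\lambda(\gamma)$
in the roots. Hence each of the two complexes $\cK$ in question pulls back to
$\cL_{\chi^c}\boxtimes\cK$ under the scaling action
$\GG_m\times X_\gamma\to X_\gamma$. Restricting to $\GG_m\times\{0\}$ gives the
vanishing. The action contracts $X_\gamma$ to the origin, so
$T_\gamma(\lambda)=R\Gamma(X_\gamma,K_\gamma(\lambda,0))$. The left-hand side
has weights $\le2|\gamma|$ and the right-hand side has weights $\ge2|\gamma|$.
\end{proof}

Let $f=\sum\gamma_x[x]$ be a geometric point of $X_\gamma$, and put
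$\kappa_x=\lambda_x-\gamma_x$ as in the introduction. Addition of divisors
$\prod_xX_{\gamma_x}\to X_\gamma$ is \'etale at the point $(\gamma_x[x])_x$.
Near this point $\Phi$ pulls back to $\pm\Phi'\prod_x\Phi_x$. Here $\Phi_x$ is
the master function on $X_{\gamma_x}$ with the single weight $\lambda_x$ placed
at $x$, and $\Phi'$ is a unit whose value at the point is
$\pm\prod_{\{x,y\}}(x-y)^{-(\kappa_x,\kappa_y)}$. The signs are irrelevant by
(a). Intermediate extension commutes with \'etale pull-back, external products
and lisse twists. So, after translating each factor, we get near this point
\begin{equation}\label{fact}
K_\gamma(\lambda,\mu)\simeq\Phi'^*\cL_\chi\otimes
\mathop{\boxtimes}_xK_{\gamma_x}(\lambda_x,0).
\end{equation}
Suppose $\gamma_x=\gamma_y$ and $x,y\notin\{0,1\}$. Then \eqref{fact} is
compatible with the exchange of the two factors, acting on the right by the
Koszul sign rule. Indeed this holds on $X^\circ_\gamma$ because of the factor
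$\cS[|\gamma|]$, and it extends by functoriality. Note also that
$K_\gamma(0,0)$ is invariant under translations.

The same description holds for any partition of the support of $f$. It also
holds near the boundary of the space $\bar X_\gamma=\prod\PP^{k_i}$ of divisors
on $\PP^1$. A change of coordinate shows that the weight placed at $\infty$ is
$\gamma-\lambda-\mu-2\rho$.

\subsection{The stalks}
We use the following theorem of Finkelberg and Schechtman (\cite{FS}, \S8). Let
$\zeta\in\CC^\times$. Let $\gf$ be the quotient of the free algebra on
generators $\theta_i$, $i\in I$, by the radical of Lusztig's form at $v=\zeta$.
Let $L_\zeta(\lambda)$ be the quotient of the free $\gf$-module of rank one by
the radical of the Shapovalov form of weight $\lambda$. Then, for the analogue
of $T_\gamma(\lambda)$ over $\CC$ with Kummer monodromy $\zeta^2$, one has
\begin{equation}\label{FS}
H^{-j}(T_\gamma(\lambda))\simeq\Tor_j^{\gf}(\CC,L_\zeta(\lambda))_\gamma.
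\end{equation}

\begin{prop}\label{stalk}
Let $(\lambda,J)$ be nonresonant. Then $T_\gamma(\lambda)=0$ unless
$\lambda-\gamma=w\cdot\lambda$ with $w\in W_J$. In that case it is a line placed
in degree $-l(w)$, and the eigenvalue $\tau'(\lambda,w)$ of $F$ on this line
has the same absolute value as $\tau(\lambda,w)$.
\end{prop}

\begin{proof}
By Lemma \ref{homog}, $T_\gamma(\lambda)$ can be nonzero only if
$c_\lambda(\gamma)=0$ and $\gamma\in Q_J$. So we may assume $J=I$.

We first check that the dimensions are the same as over $\CC$. Lift $L$ to a
strictly henselian trait of mixed characteristic. After ordering the roots,
$X^\circ_\gamma$ becomes $M_{0,|\gamma|+3}$, which is the complement of a
relative normal crossings divisor in a smooth proper scheme, and $L$ becomes
tame. Hence the nearby cycle functor $\Psi$ on $X_\gamma$ takes $j_!L$ to
$j_!L$, where $j$ is the inclusion of $X_\gamma^\circ$ (\cite{SGA}, Th.
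finitude, Appendice). By duality it takes $Rj_*L$ to $Rj_*L$. Being $t$-exact,
it takes $j_{!*}L$ to $j_{!*}L$. Now $\Psi K_\gamma(\lambda,0)$ is the
restriction of a direct image from the geometric generic fibre, and this direct
image is homogeneous as in Lemma \ref{homog}. By contraction, its stalk at the
origin of the special fibre is its global cohomology. This is the cohomology of
the geometric generic fibre, which is the stalk at the origin there. So we may
use \eqref{FS}, with $\zeta^2$ of the same order as $\chi$.

In the rest of the proof we consider only degrees $\le\beta$. By (a),
$\zeta^{2nd_i}\ne1$ for $1\le n\le|\beta|$. Hence the specialization at $\zeta$
of Lusztig's integral form is generated by the $\theta_i$, and its PBW basis is
orthogonal with nonzero norms (\cite{Lu}, 38.2.3 and 41.1). Thus this
specialization equals $\gf$. By the Levendorskii--Soibelman relations, $\gf$
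has a filtration whose associated graded algebra is a skew polynomial algebra
on the root vectors (\cite{DK}, \S1.7). The Koszul resolution then bounds the
graded dimension of $\Tor_j^\gf(\CC,L_\zeta(\lambda))$ by that of
$\bigwedge^j\gn_-\otimes L_\zeta(\lambda)$. Moreover the graded dimension of
$L_\zeta(\lambda)$ is at most that of $V(\lambda)$, since the rank of the
Shapovalov form can only drop under specialization.

By Kostant's lemma (\cite{Ko}, 5.12), the weights $\lambda-\gamma$ of
$\bigwedge\gn_-\otimes V(\lambda)$ with $c_\lambda(\gamma)=0$ are the
$w\cdot\lambda$, each occurring once, in exterior degree $l(w)$. This gives the
assertion as an upper bound. For $j=1$, it shows that $L_\zeta(\lambda)$ has no
defining relations other than the $\theta_i^{n_i}$, where
$n_i=\langle\lambda+\rho,\alpha_i^\vee\rangle$. The graded dimension of
$\gf/\sum\gf\theta_i^{n_i}$ can only increase under specialization. So
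$L_\zeta(\lambda)$ has the character of $V(\lambda)$. The Euler characteristic
of Tor is therefore Weyl's numerator, and the upper bound is attained.

By purity, $|\tau'(\lambda,w)|=q^{|\gamma|-l(w)/2}$. The $l(w)$ positive
integers $\langle\lambda+\rho,\alpha^\vee\rangle$, for $\alpha>0$ and
$w\alpha<0$, have sum $|\gamma|$. So the characters occurring in \eqref{tau}
are non trivial by (a), and $|\tau(\lambda,w)|$ has the same value.
\end{proof}

By \eqref{fact}, if $(\lambda,J)$ and $(\mu,J')$ are nonresonant, the trace
function of $K_\beta(\lambda,\mu)$ is given by \eqref{H}, with $\tau'$ in place
of $\tau$ and with $w_0\in W_J$, $w_1\in W_{J'}$. Indeed, at a closed point of
degree $e$, the cohomological degree and the Koszul rule contribute the sign
$(-1)^{l(w)e+l(w)(e-1)}=(-1)^{l(w)}$. By the definition of $L$, we have
$\tau'(0,w)=\tau(0,w)$ when $l(w)\le1$.

\subsection{Concentration of the cohomology}
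\begin{prop}\label{conc}
Put $\nu=\lambda+\mu-\beta$ and assume that $(-\nu-2\rho,\emptyset)$ is
nonresonant. Then $H^i_c(X_\beta,K_\beta(\lambda,\mu))$ is zero for $i\ne0$, and
is pure of weight $2|\beta|$ for $i=0$.
\end{prop}

\begin{proof}
By factorization, the K\"unneth formula and Lemma \ref{homog}, the direct image
of $K_\beta(\lambda,\mu)$ on $\bar X_\beta$ has zero stalk at every divisor
containing $\infty$. Hence $H_c^i=H^i$. We conclude by Artin's vanishing theorem
and Deligne's bounds on weights.
\end{proof}

\begin{prop}\label{zero}
Let $\lambda,\mu$ be any weights and $K=K_\gamma(\lambda,\mu)$. If the Euler
characteristic of $R\Gamma_c(U'_\gamma,K)$ is zero, then $\det(U'_\gamma,K)$ is
a power of $q$.
\end{prop}

\begin{proof}
Let $X'\subset\bar X_\gamma$ be the affine space of divisors avoiding $1$, and
let $j:U'_\gamma\to X_\gamma$ and $j':U'_\gamma\to X'$ be the inclusions. By
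factorization and the K\"unneth formula, the direct image of $j_!K$ on
$\bar X_\gamma$ vanishes at every divisor containing $1$. Thus
$$
R\Gamma(X_\gamma,j_!K)=R\Gamma_c(X',Rj'_*K).
$$
By Artin's theorem, the left-hand side lies in degrees $\le0$ and the right-hand
side in degrees $\ge0$. By \cite{La1}, $R\Gamma$ and $R\Gamma_c$ agree in the
Grothendieck group modulo the ideal generated by $[\barql(1)]-[\barql]$. So
$R\Gamma(X_\gamma,j_!K)$ has Euler characteristic zero, hence vanishes. The
class of $R\Gamma_c(U'_\gamma,K)$ therefore lies in that ideal.
\end{proof}

\section{Monodromy for labelled configurations}
\subsection{}
We call the elements $w\neq1$ of $W$ \emph{letters}. The letter $w$ has degree
$\delta(w)=\rho-w\rho$ and sign $\epsilon(w)=(-1)^{l(w)+1}$. We extend $\delta$
additively and $\epsilon$ multiplicatively to words. Note that
$(\delta(w),\delta(w))=2(\rho,\delta(w))$ for a letter. Put
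$D=\prod_{\alpha>0}(1-e^{-\alpha})$. Weyl's denominator formula reads
$D=1-\sum_{w\ne1}\epsilon(w)e^{-\delta(w)}$. Together with the factorization of
words into Lyndon words, it gives
\begin{equation}\label{words}
D^{-1}=\sum_{u\ {\rm word}}\epsilon(u)e^{-\delta(u)}
=\prod_{u\ {\rm primitive\ necklace}}
\bigl(1-\epsilon(u)e^{-\delta(u)}\bigr)^{-1}.
\end{equation}

Let $Y_\gamma$ be the space of finite subsets $\{t_a\}$ of
$\PP^1\setminus\{0,1,\infty\}$ labelled by letters $w_a$, whose degrees
$\delta_a$ have sum $\gamma$. It has one component for each multiset of
letters. Fix a total order on the letters and number the points accordingly.
Then
$$
\Phi=\prod_at_a^{(\lambda,\delta_a)}(1-t_a)^{(\mu,\delta_a)}
\prod_{a<b}(t_a-t_b)^{-(\delta_a,\delta_b)}
$$
is a well defined function on $Y_\gamma$. We set
$$
\cG(\lambda,\mu)=\Phi^*\cL_\chi\otimes\cS'\bigl[{\textstyle\sum_a}l(w_a)\bigr],
$$
where $\cS'$ is the sign of the permutation of the points whose letter has odd
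length.

All this is defined over $\cO=\ZZ[\xi,1/(q-1)\ell]$, where $\xi$ is a primitive
$(q-1)$-th root of unity, and $\FF$ is a residue field of $\cO$. Each component
of $Y_\gamma$ is the quotient of some $M_{0,k+3}$ by a product of symmetric
groups acting freely. Using $\bar M_{0,k+3}$ as in the proof of Proposition
\ref{stalk} and taking isotypic parts, we see that the groups
$H^i_c(Y_\gamma,\cG(\lambda,\mu))$ form lisse sheaves on ${\rm Spec}\,\cO$. A
component with $k$ points has Euler characteristic $(-1)^k$ times the number of
words formed with its letters. So, by \eqref{words}, the Euler characteristic
of $\cG(\lambda,\mu)$ is $P(\gamma)$.

\subsection{}
In this subsection we work over $\CC$. Let $m$ be a weight with
$(m,\alpha_i)>0$ for all $i$, and put
$\pi=\prod_at_a^{(m,\delta_a)}:Y_\gamma\to\GG_m$. For $k\ge1$ and $z\in\ZZ$,
let $V(k,z)$ be the class of the direct image of $\cL_{\chi^z}$ by
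$t\mapsto t^k$, in the Grothendieck group of local systems on a circle around
$0$. For $\delta\in Q$ put
$$
x(\delta,n)=(\lambda+\rho,\delta)-\tfrac n2(\delta,\delta),\qquad
y(\delta,n)=(\lambda+\mu-\gamma+\rho,\delta)+\tfrac n2(\delta,\delta).
$$

\begin{prop}\label{mono}
The sheaves $R^i\pi_!\cG(\lambda,\mu)$ are locally constant on
$\CC^\times\setminus\{1\}$. On the circle of radius $r\ne1$, their alternating
sum is
$$
-\sum_{\alpha>0}\sum_{n>0}P(\gamma-n\alpha)\,V\bigl((m,\alpha),z(\alpha,n)\bigr),
$$
where $z=x$ if $r<1$ and $z=y$ if $r>1$.
\end{prop}

\begin{proof}
Choose a smooth function $h:\CC^\times\to[0,1]$ which vanishes only at $1$ and
equals $1$ outside a compact set. For $c\in\CC$, move all the points $t_a$ by
the complete flow $\dot t=c\,h(t)t$. Then $\log\pi$ varies at the rate
$c\sum(m,\delta_a)h(t_a)$. This sum is bounded below over any compact subset of
$\CC^\times\setminus\{1\}$, because it is small only when all the $t_a$ are
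close to $1$. Dividing the vector field by it, we lift the flow $\dot s=cs$ as
long as the latter avoids $1$. Hence $\pi$ is a locally trivial fibration over
$\CC^\times\setminus\{1\}$.

A configuration with $|\pi|=r$ occupies $N\ge1$ circles around $0$ other than
the unit circle. Record the order of these circles, their position relative to
the unit circle, the necklace of letters on each of them, and the word on the
unit circle minus the point $1$. These data cut $\{|\pi|=r\}$ into finitely
many locally closed pieces $Z$. The flow with $c=\sqrt{-1}$ preserves each
piece, so each piece fibres over the circle, and we may add their
contributions.

A piece $Z$ is a manifold homotopy equivalent to a torus of dimension $N$, on
which $\pi$ is homotopic to a non trivial character. By Poincar\'e duality, its
contribution is, up to sign, the alternating sum of the homology groups of the
fibre of this character, with coefficients in a rank one local system on the
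torus. If $N\ge2$, the identity component of the kernel splits off as a factor
with Euler characteristic zero. So the contribution is zero.

Suppose $N=1$. The radius of the circle is then determined by $r$, and is less
than $1$ exactly when $r<1$. Write its necklace as $u^n$ with $u$ primitive of
degree $\delta$, and let $u'$ be the word on the unit circle. The group
$\pi_1(Z)$ is generated by the rotation through $2\pi/n$ of an equally spaced
configuration. Along a full rotation, the winding number of $\pi$ is
$n(m,\delta)$. For $r<1$, that of $\Phi$ is
$$
(\lambda,n\delta)-\sum_{a<b}(\delta_a,\delta_b)=n\,x(\delta,n),
$$
where the sum is over the points of the necklace. For $r>1$ one has to add
$(\mu,n\delta)-(n\delta,\gamma-n\delta)$, which gives $n\,y(\delta,n)$. The
generator permutes the points in cycles of length $n$, one for each letter of
$u$. So it acts by $\epsilon(u)^{n-1}$ on the product of $\cS'$ and the
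orientation sheaf. The dimension of the fibre and the shift give the sign
$-\epsilon(u')\epsilon(u)^n$.

By \eqref{words}, the sum of the $\epsilon(u')$ is $P(\gamma-n\delta)$. Write
$V=V((m,\delta),z(\delta,n))$. The total contribution of $u^n$ is then
$-P(\gamma-n\delta)$ times
$$
\begin{cases}
V&\hbox{if }\epsilon(u)=1,\\
-V&\hbox{if }\epsilon(u)=-1\hbox{ and $n$ is odd},\\
V\bigl((m,2\delta),z(2\delta,n/2)\bigr)-V
&\hbox{if }\epsilon(u)=-1\hbox{ and $n$ is even}.
\end{cases}
$$
In the last case we used $z(2\delta,n/2)=2z(\delta,n)$, and the fact that
$V(2,2z)$ is the sum of $\cL_{\chi^z}$ and of its twist by the local system
with monodromy $-1$. Summing over $u$ and $n$ we find
$$
-\sum_{\delta,n}b_\delta\,P(\gamma-n\delta)\,V\bigl((m,\delta),z(\delta,n)\bigr),
$$
where each primitive necklace $u$ contributes $\epsilon(u)$ to $b_{\delta(u)}$,
and also $1$ to $b_{2\delta(u)}$ if $\epsilon(u)=-1$. By \eqref{words},
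$\prod(1-e^{-\delta})^{b_\delta}=D$. Hence $b_\delta=1$ if $\delta$ is a
positive root, and $b_\delta=0$ otherwise.
\end{proof}

\section{Determinants away from the marked points}
\subsection{}
We need the following consequence of the product formula.

\begin{lem}\label{laumon}
Let $\cK$ be an integral linear combination of sheaves on $\GG_m$ over a finite
field, which are lisse outside $1$ and tame at $0$ and $\infty$. Suppose that
the classes of $\cK$ in the Grothendieck groups of the inertia groups at $0$
and at $\infty$ vanish. Then $\det(\GG_m,\cK\otimes\cL)=\det(\GG_m,\cK)$ for
every Kummer sheaf $\cL$.
\end{lem}

\begin{proof}
The two objects have the same rank and the same Euler characteristic. By
\cite{La2}, 3.2.1.1, it is therefore enough to compare their local constants
for the form $ds/s$. These are trivial outside $0,1,\infty$. They agree at $1$,
since $\cL$ is trivial on the henselization at $1$. At $0$ and $\infty$ the
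form has a simple pole, so the constant $\varepsilon_0$ of a tame
representation is invariant under unramified twists (\cite{La2}, 3.1.5.5). Two
irreducible tame representations with a common constituent on inertia differ by
such a twist. Thus $\varepsilon_0$ depends only on the class of the restriction
to inertia, and it equals $1$ for both objects.
\end{proof}

\subsection{}
Let $\TT=\CC^\times/\RR_{>0}$, written additively, and denote by $[a]$ the
class of $a$. Put $\Gamma(x)=[g(x)]$. As $\chi(-1)=1$, we have
$\Gamma(-x)=-\Gamma(x)$ for all $x\in\ZZ$. Also $\Gamma(0)=0$.

\begin{prop}\label{verma}
For all weights $\lambda,\mu$, the Euler characteristic of
$R\Gamma_c(U_\gamma,K_\gamma(\lambda,\mu))$ is $P(\gamma)$. The difference
between $[\det(U_\gamma,K_\gamma(\lambda,\mu))]$ and
\begin{multline*}
\sum_{\alpha>0}\sum_{n>0}P(\gamma-n\alpha)
\Bigl(\Gamma\bigl((\lambda+\rho,\alpha)-nd_\alpha\bigr)
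+\Gamma\bigl((\mu+\rho,\alpha)-nd_\alpha\bigr)\\
-\Gamma\bigl((\lambda+\mu-\gamma+\rho,\alpha)+nd_\alpha\bigr)\Bigr)
\end{multline*}
does not depend on $\lambda$ and $\mu$.
\end{prop}

\begin{proof}
Stratify $U_\gamma$ by the multiplicities of the divisor, and apply
\eqref{fact} and Proposition \ref{stalk} for $(0,I)$. The strata on which
$K_\gamma(\lambda,\mu)$ is nonzero are, up to universal homeomorphism, the
components of $Y_\gamma$. On each of them the complex is $\cG(\lambda,\mu)$
twisted by the constant $\prod_a\tau'(0,w_a)$. The first assertion follows from
(2.1). The twists change the determinant by a factor independent of $\lambda$
and $\mu$, so it suffices to treat $\det(Y_\gamma,\cG(\lambda,\mu))$.

For $x,z\in\ZZ$, let $\cK_{x,z}$ be the complex $\cL_\chi(t^x(1-t)^z)[1]$ on
$\GG_m\setminus\{1\}$, extended by zero to $\GG_m$. Put
$b(x,z)=\det(\GG_m,\cK_{x,z})$. The evaluation of Jacobi sums gives
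$$
[b(x,z)]=\Gamma(x)+\Gamma(z)-\Gamma(x+z).
$$
(If one of $\chi^x,\chi^z,\chi^{x+z}$ is trivial, both sides are zero.) Let $m$
be as in (2.2) and write $x=x(\alpha,n)$, $y=y(\alpha,n)$. We claim that
\begin{equation}\label{shift}
\frac{\det(Y_\gamma,\cG(\lambda+m,\mu))}{\det(Y_\gamma,\cG(\lambda,\mu))}
=\prod_{\alpha>0}\prod_{n>0}
\Bigl(\frac{b(x+(m,\alpha),y-x)}{b(x,y-x)}\Bigr)^{P(\gamma-n\alpha)}.
\end{equation}
By (2.1), both sides are values at a Frobenius element of continuous characters
of $\pi_1({\rm Spec}\,\cO)$. By Chebotarev's theorem it is enough to prove
\eqref{shift} over almost all residue fields of $\cO$.

Let $\cK^{\alpha,n}$ be the direct image of $\cK_{x,y-x}$ by
$t\mapsto t^{(m,\alpha)}$. Over $\CC$ it is lisse outside $1$, with class
$-V((m,\alpha),x)$ at $0$ and $-V((m,\alpha),y)$ at $\infty$. Consider
$$
\cK=R\pi_!\cG(\lambda,\mu)-\sum_{\alpha,n}P(\gamma-n\alpha)\,\cK^{\alpha,n}.
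$$
By Proposition \ref{mono}, its terms are lisse outside $1$ over $\CC$, and its
classes at $0$ and $\infty$ vanish. By constructibility the terms are lisse on
$\PP^1\setminus\{0,1,\infty\}$ over a dense open subset of ${\rm Spec}\,\cO$.
By Abhyankar's lemma they are tame on each fibre over this subset, with the
same local monodromy as over $\CC$. So Lemma \ref{laumon} applies to these
fibres. Since $\cG(\lambda+m,\mu)=\cG(\lambda,\mu)\otimes\pi^*\cL_\chi$, it
gives \eqref{shift}.

Thus the difference in the statement is invariant under
$\lambda\mapsto\lambda+m$. The weights $m$ generate $\Lambda$, so it is
independent of $\lambda$. The substitution $t\mapsto1-t$ exchanges $\lambda$ and
$\mu$, so it is also independent of $\mu$.
\end{proof}

\section{Proof of the Main Theorem}
\subsection{A formal identity}
We use formal series $\sum a_\kappa e^\kappa$ with coefficients in $\ZZ$ or
$\TT$, supported in a set $\kappa_0-Q^+$. Put
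$$
j(\kappa,\alpha,n)=\Gamma\bigl((\kappa+\rho,\alpha)-nd_\alpha\bigr)
-\Gamma(nd_\alpha),\qquad
\cJ(e^\kappa)=\sum_{\alpha>0}\sum_{n>0}j(\kappa,\alpha,n)e^{\kappa-n\alpha},
$$
and extend $\cJ$ additively to series with integer coefficients. Let
$(\lambda,J)$ be a marked weight. For $\kappa\in\lambda+Q$ put
$A_\kappa=\sum_{w\in W_J}(-1)^{l(w)}e^{w\cdot\kappa}$, and let
$$
\Theta_\lambda=\sum_{w\in W_J}(-1)^{l(w)}[\tau(\lambda,w)]e^{w\cdot\lambda},
\qquad
B_\lambda=\sum_{\alpha>0}\sum_{n>0}j(\lambda,\alpha,n)A_{\lambda-n\alpha}.
$$
In $B_\lambda$ we impose the condition
$2n<\langle\lambda+\rho,\alpha^\vee\rangle$ when $\alpha\in R_J$. The next lemma
is modelled on Jantzen's sum formula (\cite{J}, II.8.19).

\begin{lem}\label{jantzen}
We have $\cJ(A_\lambda)+\Theta_\lambda=B_\lambda$.
\end{lem}

\begin{proof}
Note that $j(w\cdot\lambda,w\alpha,n)=j(\lambda,\alpha,n)$. The group $W_J$
permutes the positive roots outside $R_J$, so these roots contribute equally to
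$\cJ(A_\lambda)$ and to $B_\lambda$.

Let $\alpha\in R_J$ be positive. Group the elements of $W_J$ in pairs
$\{w,s_\alpha w\}$ with $a=\langle w(\lambda+\rho),\alpha^\vee\rangle>0$. For
$n>a$, the term $(w,\alpha,n)$ of $\cJ(A_\lambda)$ cancels the term
$(s_\alpha w,\alpha,n-a)$, because $\Gamma$ is odd. The term $(w,\alpha,a)$
equals $(-1)^{l(w')}\Gamma((\lambda+\rho,\alpha'))e^{w'\cdot\lambda}$, where
$w'=s_\alpha w$ and $\alpha'=w^{-1}\alpha$. Here $\alpha'>0$ and $w'\alpha'<0$.
By \eqref{tau}, these terms add up to $-\Theta_\lambda$.

There remain the terms
$(-1)^{l(w)}j(\lambda,\alpha',n)e^{w\cdot(\lambda-n\alpha')}$, with
$\alpha'\in R_J$ positive, $w\alpha'>0$ and
$0<n<a=\langle\lambda+\rho,\alpha'^\vee\rangle$. Such a term vanishes if $2n=a$,
and is unchanged under $(w,n)\mapsto(ws_{\alpha'},a-n)$. So the condition
$w\alpha'>0$ may be replaced by $2n<a$, which gives the rest of $B_\lambda$.
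\end{proof}

\subsection{The constants}
In a series with top exponent $\kappa_0$, we now consider only the coefficients
of $e^{\kappa_0-\gamma}$ with $\gamma\le\beta$, and we write $\equiv$ for their
equality. Put
$$
E(X,Y)=\bigl(\cJ(X)Y+X\cJ(Y)\bigr)/D-\cJ(XY/D).
$$
Proposition \ref{verma} says that there is a series
$C=\sum_{\gamma>0}C_\gamma e^{-\gamma}$, with $C_\gamma\in\TT$, such that for
all weights $\lambda,\mu$
\begin{equation}\label{EC}
\sum_\gamma[\det(U_\gamma,K_\gamma(\lambda,\mu))]\,e^{\lambda+\mu-\gamma}
\equiv E(e^\lambda,e^\mu)+Ce^{\lambda+\mu}/D.
\end{equation}
For $(\lambda,J)$ nonresonant, put
$$
Z_\lambda=\sum_{w\in W_J,\ \lambda-w\cdot\lambda\le\beta}
(-1)^{l(w)}[\tau'(\lambda,w)/\tau(\lambda,w)]\,e^{w\cdot\lambda}.
$$

\begin{lem}\label{support}
Let $(\lambda,I)$ be nonresonant. If $\gamma\le\beta$ is minimal such that
$e^{\lambda-\gamma}$ has nonzero coefficient in $Z_\lambda+CA_\lambda$, then
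$\lambda-\gamma$ is a weight of $V(\lambda)$.
\end{lem}

\begin{proof}
Take any weight $\mu$, and stratify $U'_\gamma$ by the part $\gamma_0$ of the
divisor at $0$. The stratum is $U_{\gamma-\gamma_0}$. By factorization,
$K_\gamma(\lambda,\mu)$ restricts on it to
$T_{\gamma_0}(\lambda)\otimes K_{\gamma-\gamma_0}(\lambda-\gamma_0,\mu)$. By
Propositions \ref{stalk} and \ref{verma}, the Euler characteristic on
$U'_\gamma$ is therefore the coefficient $N(\lambda-\gamma)$ of
$e^{\lambda-\gamma}$ in $A_\lambda/D=\ch V(\lambda)$. By \eqref{EC}, the series
$\sum_\gamma[\det(U'_\gamma,K_\gamma(\lambda,\mu))]e^{\lambda+\mu-\gamma}$ is
$$
E(A_\lambda,e^\mu)+(CA_\lambda+\Theta_\lambda+Z_\lambda)e^\mu/D.
$$
By Lemma \ref{jantzen} this equals
\begin{equation}\label{three}
B_\lambda e^\mu/D
+\bigl(\ch V(\lambda)\,\cJ(e^\mu)-\cJ(\ch V(\lambda)\,e^\mu)\bigr)
+(Z_\lambda+CA_\lambda)e^\mu/D.
\end{equation}

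Suppose that $\kappa=\lambda-\gamma$ is not a weight of $V(\lambda)$. By
Proposition \ref{zero}, the coefficient of $e^{\kappa+\mu}$ in \eqref{three} is
zero. The first term does not contribute to it. Indeed, for the pairs
$(\alpha,n)$ occurring in $B_\lambda$, the element $\lambda+\rho-n\alpha$ is a
weight of $V(\lambda+\rho)$. So $A_{\lambda-n\alpha}/D$ is zero or
$\pm\ch V(\lambda')$ with $\lambda'\le\lambda$. The second term contributes
$$
\sum_{\alpha>0}\sum_{n>0}N(\kappa+n\alpha)
\Bigl(\Gamma\bigl((\mu+\rho,\alpha)-nd_\alpha\bigr)
-\Gamma\bigl((\mu+\kappa+\rho,\alpha)+nd_\alpha\bigr)\Bigr).
$$
Strings of weights are unbroken. So, for each $\alpha$, the inner sum either has
no nonzero term or may be extended to all $n\in\ZZ$. In the latter case the
involution $n\mapsto-n-\langle\kappa,\alpha^\vee\rangle$ preserves
$N(\kappa+n\alpha)$ and exchanges the two values of $\Gamma$, so the sum is
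zero. Hence the third term has zero coefficient as well. By minimality of
$\gamma$, this is the coefficient of $e^\kappa$ in $Z_\lambda+CA_\lambda$, a
contradiction.
\end{proof}

\begin{prop}\label{const}
We have $C\equiv0$. For every nonresonant $(\lambda,J)$ and every $w\in W_J$
with $\lambda-w\cdot\lambda\le\beta$, we have
$\tau'(\lambda,w)=\tau(\lambda,w)$.
\end{prop}

\begin{proof}
Recall that a weight $\kappa\ne\lambda$ of $V(\lambda)$ satisfies
$\|\kappa\|\le\|\lambda\|$ and $\|\kappa+\rho\|<\|\lambda+\rho\|$. In
particular $w\cdot\lambda$ is not a weight of $V(\lambda)$ for $w\ne1$.

For $\lambda=0$, Lemma \ref{support} gives $Z_0+CD\equiv0$. Suppose
$C\not\equiv0$, and let $\gamma$ be minimal with $C_\gamma\neq0$. Then
$e^{-\gamma}$ occurs in $Z_0$, so $\gamma=\rho-w\rho$ with $l(w)\ge2$. Thus
$c_0(\gamma)=0$, and $\gamma$ involves at least two simple roots. Let
$\alpha_i$ be one of them and take $\lambda=\omega_i$. Since
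$c_\lambda(\gamma)=(\lambda,\gamma)>0$, the term $e^{\lambda-\gamma}$ does not
occur in $Z_\lambda$. Its coefficient in $Z_\lambda+CA_\lambda$ is therefore
$C_\gamma\neq0$. Choose $\gamma'\le\gamma$ minimal such that
$e^{\lambda-\gamma'}$ occurs in $Z_\lambda+CA_\lambda$. By Lemma \ref{support},
$\lambda-\gamma'$ is a weight of $V(\lambda)$. We cannot have $\gamma'=\gamma$,
because
$$
\|\lambda-\gamma\|^2-\|\lambda\|^2=2(\rho-\omega_i,\gamma)>0.
$$
So $\gamma'<\gamma$, and $e^{\lambda-\gamma'}$ occurs in $Z_\lambda$. Then
$\lambda-\gamma'=w'\cdot\lambda$ with $w'\neq1$, which is impossible. Hence
$C\equiv0$.

For the second assertion we pass to the subdiagram $J$, so that $J=I$. Lemma
\ref{support} now gives $Z_\lambda\equiv0$. Thus $\tau'/\tau$ is a positive real
number, and it has absolute value $1$ by Proposition \ref{stalk}.
\end{proof}

\subsection{End of the proof}
Let $(\lambda,J)$ and $(\mu,J')$ be marked weights and $\nu=\lambda+\mu-\beta$.
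We define $H$, $S$, $M$ and $\Pi$ as in the introduction, with the following
changes. In \eqref{H} we require $w_0\in W_J$ and $w_1\in W_{J'}$. In \eqref{M}
we sum over $W_J\times W_{J'}$. In \eqref{Pi} the upper bounds on $n$ are
imposed only for $\alpha\in R_J$ and $\alpha\in R_{J'}$ respectively.

\begin{theorem}\label{general}
Assume {\rm(a)} and {\rm(b)}, and that $(\lambda,J)$, $(\mu,J')$ and
$(-\nu-2\rho,\emptyset)$ are nonresonant. Then
$H^0_c(X_\beta,K_\beta(\lambda,\mu))$ has dimension $M=M(\lambda,\mu,\nu)$ and
is pure of weight $2|\beta|$. On this space $F$ has trace $S(\lambda,\mu,\nu)$
and determinant $q^{M|\beta|}\,\Pi(\lambda,\mu,\nu)$.
\end{theorem}

\begin{proof}
By (1.2) and Proposition \ref{const}, the trace function of
$K=K_\beta(\lambda,\mu)$ is $H$. The assertions on purity and on the trace follow
from Proposition \ref{conc} and the trace formula.

Stratify $X_\beta$ by the parts of the divisor at $0$ and $1$, and argue as in
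Lemma \ref{support}. The Euler characteristic is the coefficient of $e^\nu$ in
$A_\lambda A_\mu/D$, which is $M$. By \eqref{EC}, Proposition \ref{const} and
Lemma \ref{jantzen}, $[\det(X_\beta,K)]$ is the coefficient of $e^\nu$ in
$$
E(A_\lambda,A_\mu)+(\Theta_\lambda A_\mu+A_\lambda\Theta_\mu)/D
=(B_\lambda A_\mu+A_\lambda B_\mu)/D-\cJ(A_\lambda A_\mu/D).
$$
This coefficient is $[\Pi(\lambda,\mu,\nu)]$. By purity the determinant has
absolute value $q^{M|\beta|}$. It remains to see that $|\Pi|=1$. For this we
check that each Gauss sum with nonzero exponent in \eqref{Pi} has a non trivial
character.

If $M(\lambda,\mu,\nu+n\alpha)\ne0$, then $n\alpha\le\beta$. We conclude by (a)
and the equality $c_{-\nu-2\rho}(n\alpha)=-n((\nu+\rho,\alpha)+nd_\alpha)$. If
$M(\lambda-n\alpha,\mu,\nu)\neq0$, there is $w\in W_J$ with
$\gamma:=\lambda-w\cdot(\lambda-n\alpha)\le\beta$. If $w\alpha>0$, then
$\gamma\ge nw\alpha$. Otherwise $\alpha\in R_J$ and $\gamma\ge-(a-n)w\alpha$,
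where $a=\langle\lambda+\rho,\alpha^\vee\rangle>2n$. In both cases $\gamma>0$ and
$n\le|\beta|$, so $\chi^{nd_\alpha}\neq1$. Moreover $c_\lambda(\gamma)=nx$ with
$x=(\lambda+\rho,\alpha)-nd_\alpha$. If $\chi^x=1$, nonresonance gives
$\alpha\in R_J$ and $x=0$. Then $n=a$, which is excluded. The factors attached
to $\mu$ are treated in the same way.
\end{proof}

In the situation of the Main Theorem we take $J=J'=I$. For $0<\gamma\le\beta$
we have $0<(\gamma,\gamma)/2\le3|\beta|^2$, and
$0<(\kappa+\rho,\gamma)\le(\lambda+\mu+2\rho,\beta)$ for
$\kappa\in\{0,\omega_i,\lambda,\mu,\nu\}$. So all the exponents in the
hypotheses of Theorem \ref{general} are smaller in absolute value than the
order of $\chi$, and $c_{-\nu-2\rho}(\gamma)<0$. These hypotheses therefore
hold, and the Main Theorem is proved.\qed

\subsection{Two examples}
We first prove \eqref{weyl}. Take $\mu=\lambda^*$ and $\nu=0$. The exponents in
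the first two lines of \eqref{Pi} vanish, since $A_{\lambda-n\alpha}/D$ is zero
or $\pm\ch V(\lambda')$ with $\lambda'\ne\lambda$, and similarly for $\mu$. Write
$M(\kappa)=M(\lambda,\lambda^*,\kappa)$ and $h=\langle\rho,\alpha^\vee\rangle$.
We have $M(n\alpha)=-M(-(n+h)\alpha)$ and $M(0)=1$. Also $M(-n\alpha)=0$ for
$0<n<h$, because $\rho-n\alpha$ is then singular. So the root $\alpha>0$
contributes to $\Pi$ the factor
$$
g((\rho,\alpha))\prod_{n>0}g(nd_\alpha)^{M(n\alpha)+M(-n\alpha)}.
$$
Let $O$ be a $W$-orbit of roots. By Weyl's integration formula,
$\sum_{\alpha\in O}M(n\alpha)$ is the sum of $(-1)^{l(w)}$ over the pairs
$(w,\alpha)\in W\times O$ with $w(\lambda+\rho)=\lambda+\rho-n\alpha$. Comparing
norms, this equation means that $n=\langle\lambda+\rho,\alpha^\vee\rangle$ and
$w=s_\alpha$. Formula \eqref{weyl} follows.

Next we give the analogue of the integrals of \cite{TV} and \cite{W}. Let
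$\gg={\mathfrak{sl}}_{r+1}$, with $d_\alpha=d$. Take $J=\{1,\dots,r-1\}$,
$J'=\emptyset$, $(\lambda,\alpha_j)=0$ for $j\in J$, and $(\lambda,\alpha_r)=a$.
Suppose $0=k_0\le k_1\le\dots\le k_r$, and put
$\alpha_{st}=\alpha_s+\dots+\alpha_t$. Under the hypotheses of Theorem
\ref{general},
\begin{equation}\label{An}
S(\lambda,\mu,\nu)=q^{|\beta|}\prod_{u=0}^{k_r-1}g(a-ud)
\prod_{s=1}^r\prod_{n=1}^{k_s-k_{s-1}}\Bigl(\frac1{g(nd)}
\prod_{t=s}^r\frac{g((\mu+\rho,\alpha_{st})-nd)}{g((\nu+\rho,\alpha_{st})+nd)}
\Bigr).
\end{equation}
To see this, put $x_s=e^{-\alpha_{sr}}$. Then
$A_\lambda/D=e^\lambda\prod(1-x_s)^{-1}$ and
$e^{-\beta}=\prod x_s^{k_s-k_{s-1}}$. This gives $M=1$ and the factors
involving $\mu$ and $\nu$. For the pairs $(\alpha,n)$ occurring in $B_\lambda$,
the quotient $A_{\lambda-n\alpha}/A_\lambda$ vanishes unless
$\alpha=\alpha_{r-j,r}$ with $n>j$. In that case it is $(-1)^j$ times the Schur
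function $s_{(n-j,1^j)}(x)$, and $(\lambda+\rho,\alpha)-nd=a-(n-j-1)d$. The
remaining factors now come from the classical identities
$$
\sum_j(-1)^js_{(n-j,1^j)}=\sum_sx_s^n,\qquad
\sum_j(-1)^js_{(u,1^j)}=\prod_s(1-x_s)\sum_{k\ge u}s_{(k)}.
$$
For $r=1$, \eqref{An} is the formula of Anderson and Evans for these
parameters.

\subsection{Remark}
The complex $K_\beta(\lambda,\mu)$ is also defined when $\chi(-1)=-1$. The lift
of $\chi$ to the quadratic extension of $\FF$ has the same order and is trivial
on $-1$. By the Hasse--Davenport relation, lifting squares each Gauss sum.
Hence the dimension and purity statements of Theorem \ref{general} remain true,
and the determinant is $\pm q^{M|\beta|}\Pi(\lambda,\mu,\nu)$. For $M=1$, the
sum of the trace function of $K_\beta(\lambda,\mu)$ is thus still a product of
Gauss sums, up to a sign which we have not determined.

\subsection{Remark}
Let $S^\circ$ be the part of $S(\lambda,\mu,\nu)$ coming from $X^\circ_\beta$.
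The proof of Proposition \ref{conc} shows that $H^i_c=H^i$ also for the
extension by zero $j_!L$, and hence for the kernel of
$j_!L\to K_\beta(\lambda,\mu)$. So $S^\circ$ is a trace on a space of dimension
$|\beta|!/\prod k_i!$. This is why the other terms of \eqref{H} are needed for
an exact evaluation in higher rank. As the kernel has weights less than
$2|\beta|$, we get
$$
|S^\circ-S(\lambda,\mu,\nu)|\le\frac{|\beta|!}{\prod k_i!}\,q^{|\beta|-1/2}.
$$
For $M=1$, the product $q^{|\beta|}\Pi(\lambda,\mu,\nu)$ is therefore also the
main term of $S^\circ$.

\begin{thebibliography}{BBD}
\bibitem[A]{A} G. W. Anderson, \emph{The evaluation of Selberg sums}, C. R.
Acad. Sci. Paris S\'er. I \textbf{311} (1990), 469--472.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BBF]{BBF} B. Brubaker, D. Bump and S. Friedberg, \emph{Twisted Weyl
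group multiple Dirichlet series: the stable case}, Progr. Math. \textbf{258}
(2008), 1--26.

\bibitem[DK]{DK} C. De Concini and V. Kac, \emph{Representations of quantum
groups at roots of $1$}, Progr. Math. \textbf{92} (1990), 471--506.

\bibitem[DL1]{DL1} J. Denef and F. Loeser, \emph{D\'etermination
g\'eom\'etrique des sommes de Selberg-Evans}, Bull. Soc. Math. France
\textbf{122} (1994), 533--551.

\bibitem[DL2]{DL2} J. Denef and F. Loeser, \emph{Character sums associated to
finite Coxeter groups}, Trans. Amer. Math. Soc. \textbf{350} (1998),
5047--5066.

\bibitem[E1]{E1} R. J. Evans, \emph{Identities for products of Gauss sums over
finite fields}, Enseign. Math. \textbf{27} (1981), 197--209.

\bibitem[E2]{E2} R. J. Evans, \emph{The evaluation of Selberg character sums},
Enseign. Math. \textbf{37} (1991), 235--248.

\bibitem[FS]{FS} M. Finkelberg and V. Schechtman, \emph{Localization of
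$\mathfrak u$-modules. II. Configuration spaces and quantum groups},
arXiv:q-alg/9412017. Also Part II of R. Bezrukavnikov, M. Finkelberg and V.
Schechtman, \emph{Factorizable sheaves and quantum groups}, Lecture Notes in
Math. \textbf{1691}, 1998.

\bibitem[FW]{FW} P. J. Forrester and S. O. Warnaar, \emph{The importance of the
Selberg integral}, Bull. Amer. Math. Soc. \textbf{45} (2008), 489--534.

\bibitem[J]{J} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd
ed., Amer. Math. Soc., 2003.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized
Borel-Weil theorem}, Ann. of Math. \textbf{74} (1961), 329--387.

\bibitem[La1]{La1} G. Laumon, \emph{Comparaison de caract\'eristiques
d'Euler-Poincar\'e en cohomologie $\ell$-adique}, C. R. Acad. Sci. Paris
S\'er. I \textbf{292} (1981), 209--212.

\bibitem[La2]{La2} G. Laumon, \emph{Transformation de Fourier, constantes
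d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES
\textbf{65} (1987), 131--210.

\bibitem[Lo]{Lo} F. Loeser, \emph{Arrangements d'hyperplans et sommes de
Gauss}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991), 379--400.

\bibitem[LS]{LS} J. Lyu and A. Smirnov, \emph{$A_1$-Coulomb branches over
finite fields and Selberg character sums}, arXiv:2609.01443.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Progr.
Math. \textbf{110}, 1993.

\bibitem[MT]{MT} K. Mimachi and T. Takamuki, \emph{A generalization of the beta
integral arising from the Knizhnik-Zamolodchikov equation for the vector
representations of types $B_n$, $C_n$ and $D_n$}, Kyushu J. Math. \textbf{59}
(2005), 117--126.

\bibitem[MV]{MV} E. Mukhin and A. Varchenko, \emph{Remarks on critical points
of phase functions and norms of Bethe vectors}, Adv. Stud. Pure Math.
\textbf{27} (2000), 239--246.

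\bibitem[RV]{RV} R. Rim\'anyi and A. Varchenko, \emph{The $\FF_p$-Selberg
integral of type $A_n$}, arXiv:2012.01391.

\bibitem[Sa]{Sa} W. Sawin, \emph{General multiple Dirichlet series from
perverse sheaves}, J. Number Theory \textbf{262} (2024).

\bibitem[SGA]{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)},
Lecture Notes in Math. \textbf{569}, 1977.

\bibitem[SW]{SW} W. Sawin and I. Whitehead, \emph{Functional equations of
axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra},
arXiv:2507.08662.

\bibitem[TV]{TV} V. Tarasov and A. Varchenko, \emph{Selberg-type integrals
associated with $\mathfrak{sl}_3$}, Lett. Math. Phys. \textbf{65} (2003),
173--185.

\bibitem[W]{W} S. O. Warnaar, \emph{A Selberg integral for the Lie algebra
$A_n$}, Acta Math. \textbf{203} (2009), 269--304.
\end{thebibliography}

\end{document}
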